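\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\card}{card}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[Linear quotients of fundamental groups]{Linear quotients of the fundamental group of projective curves in positive characteristic}
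\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that every smooth projective curve of genus at least two over an algebraically closed field of characteristic $p$ has a connected \'etale cover with group $\PSL_n(q)$ or $\PGL_n(q)$, whenever $n$ is a prime dividing $q-1$, $p\nmid nq$, and $q$ exceeds an absolute constant. This follows from an exact formula for a signed count of covers, which holds for all curves even when $p$ divides the order of the group.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic $p>0$. For a smooth affine curve $C$ over $k$, the finite quotients of $\pi_1(C)$ were determined by Raynaud \cite{Ra1} and Harbater \cite{Ha}. Kumar \cite{Ku} proved that the commutator subgroup $\pi_1^c(C)$ is a free profinite group of rank $\card(k)$. One step in his proof is that $\pi_1^c(C)$ maps onto $\card(k)$ copies of each finite simple group. These results depend on wildly ramified covers, which can be deformed while $C$ stays fixed.

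From now on $X$ is a smooth connected \emph{projective} curve over $k$ of genus $g\ge2$. Its \'etale covers are rigid, and the finite quotients of $\pi_1(X)$ are not known (see \cite{HOPS}). Let $\Phi$ be the free group on $a_1,b_1,\dots,a_g,b_g$, let $c=\prod a_ib_ia_i^{-1}b_i^{-1}$, and let $\pi_g$ be the quotient of $\Phi$ by the relation $c=1$. A lift of $X$ to characteristic zero gives Grothendieck's specialization map \cite{SGA1}
$$\mathrm{sp}\colon\hat\pi_g\twoheadrightarrow\pi_1(X),$$
which is an isomorphism on maximal prime-to-$p$ quotients. Call a homomorphism from $\pi_g$ to a finite group \emph{good} if it factors through $\mathrm{sp}$, and \emph{bad} otherwise. When $p$ divides the order of a group, all surjections onto it may be bad. We show that this does not happen for a family of linear groups, uniformly in $X$, $g$ and $p$.

Throughout, $n$ is a prime and $q$ is a prime power with
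$$q\equiv1\pmod n,\qquad p\nmid nq.$$
Put $\epsilon=-1$ if $n=2$ and $q\equiv3\pmod4$, and $\epsilon=1$ otherwise.

\begin{thm}\label{main}
There is an absolute constant $q_0$ such that for $q\ge q_0$ at least one of $\PSL_n(q)$ and $\PGL_n(q)$ is a quotient of $\pi_1(X)$. If moreover $p\nmid q-\epsilon$, then $\PSL_n(q)$ is a quotient of $\pi_1(X)$.
\end{thm}

Nothing is assumed about the $p$-rank or the field of definition of $X$, and the Sylow $p$-subgroups may be large and nonabelian.

The theorem comes from a counting formula. Write $\FF=\FF_q$, $G=\PGL_n(q)$ and $N=n(n-1)/2$, and let $\mu\subset\FF^\times$ be the subgroup of order $n$. Fix a character $\lambda\colon\FF^\times\to\CC^\times$ of order $n$. Then $\Lambda=\lambda\circ\det$ is a character of $\GL_n(q)$ and of $G$. A homomorphism $\rho\colon\pi_g\to G$ lifts to $\Phi\to\GL_n(q)$, and the image of $c$ is a scalar $\omega(\rho)\in\mu$ independent of the lift. For a character $\alpha$ of $\mu$ and a character $a$ of $\pi_1(X)$, put
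$$N_\alpha(a)=\sum_{\substack{\rho\colon\pi_1(X)\to G\\ \Lambda\circ\rho=a}}\alpha(\omega(\rho)).$$
Finally let $\alpha_0=\lambda^N|_\mu$, which is trivial exactly when $\epsilon=1$, and put
$$t(\alpha_0)=(q-1)^{n-1},\qquad t(\alpha)=\frac{q^n-1}{q-1}\quad\text{for }\alpha\ne\alpha_0.$$
The only prime dividing both numbers is $n$. So there is always an $\alpha$ with $p\nmid t(\alpha)$, and $\alpha=1$ has this property exactly when $p\nmid q-\epsilon$.

\begin{thm}\label{exact}
Suppose $p\nmid t(\alpha)$. For every character $a$ of $\pi_1(X)$ of order $n$,
$$N_\alpha(1)-N_\alpha(a)=|G|\,\bigl(q^Nt(\alpha)\bigr)^{2g-2}.$$
\end{thm}

For the simple groups above, this gives the projective analogue of the step in \cite{Ku} mentioned earlier.

\begin{cor}\label{comm}
If $q\ge q_0$, then $\pi_1^c(X)$ maps onto the product of countably many copies of $\PSL_n(q)$.
\end{cor}

\begin{proof}
Fix a character $a$ of $\pi_1(X)$ of order $n$. Let $X'\to X$ run through connected abelian \'etale covers of unbounded degree prime to $n$. Proposition \ref{reduction}, applied to $X'$ and $a$, gives arbitrarily many homomorphisms $\pi_1(X')\to G$ which map the normal subgroup $\pi_1^c(X)$ onto $\PSL_n(q)$. Their restrictions to $\pi_1^c(X)$ are distinct, since $\PSL_n(q)$ has trivial centralizer in $G$. So $\pi_1^c(X)$ has infinitely many open normal subgroups with quotient $\PSL_n(q)$.
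\end{proof}

We do not prove that $\pi_1^c(X)$ is free. That would require all finite simple groups, and Remark \ref{limit} explains where the method stops. The method does give a congruence for arbitrary finite groups.

\begin{thm}\label{cong}
Let $H$ be a finite group. Let $m$ be an integer prime to $p$ which divides the order of the centre of $C_H(u)$ for every $u\in H$ of order $p$. Then
$$|\Hom(\pi_1(X),H)|\equiv|\Hom(\pi_g,H)|\pmod{m^{2g-1}}.$$
\end{thm}

The numbers $|\Hom(\pi_1(X),H)|$ determine $\pi_1(X)$, and they do vary with $X$. Indeed, Tamagawa \cite{Ta} showed that only finitely many curves over $\bar\FF_p$ of genus $g\geq 2$ share a fundamental group. Stevenson \cite{St} realized many groups over generic curves by patching. Pacheco and Stevenson \cite{PS} and Borne \cite{Bo} treated extensions by $p$-groups in terms of Hasse--Witt invariants. Raynaud \cite{Ra2} and Obus \cite{Ob} gave criteria for good reduction of three-point covers with cyclic Sylow $p$-subgroups.

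Our proof cuts a bad cover into a part over an affinoid and parts over finitely many residue discs. This goes back to Raynaud \cite{Ra2}. Bouw and Wewers \cite{BW} counted good covers by subtracting bad ones, after classifying their stable reductions. Here no classification is needed. The part over the affinoid is twisted by a prime-to-$p$ torsor from the special fibre, and the bad covers cancel along the orbits of this operation. In characteristic zero, signed counts of this type underlie the work of Hausel and Thaddeus \cite{HT} and of Hausel and Rodriguez-Villegas \cite{HRV}. The Hall algebra argument in Lemma \ref{reducible} adapts Reineke's method for counting simple modules \cite{Re}.

Section \ref{groups} contains the group theory and deduces Theorem \ref{main} from Theorem \ref{exact}. Section \ref{covers} proves Theorems \ref{exact} and \ref{cong}. The classification of finite simple groups is used only in Lemma \ref{small}.

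\section{Finite group theory}\label{groups}

Let $H_1=\Phi^{ab}/n=\pi_1(X)^{ab}/n$. For a function $f$ on the character group of $H_1$ and a constant $C$, Fourier inversion gives
\begin{equation}\label{fourier}
\sum_a a(v)f(a)=C\ \text{ for all }v\ne0
\quad\Longrightarrow\quad f(1)-f(a)=C\ \text{ for all }a\ne1.
\end{equation}
The automorphisms of $\Phi$ fixing $c$ act transitively on $H_1\setminus\{0\}$, because they induce the whole symplectic group. So any $v\ne0$ is the class of $b_1$ for a suitable choice of generators, and this choice does not affect $\omega$. Define the \emph{weight} of $\rho\colon\pi_g\to G$ by
$$w(\rho)=\Lambda(\rho(b_1))\,\alpha(\omega(\rho)).$$

\begin{lm}\label{top}
The sum of $w(\rho)$ over all $\rho\in\Hom(\pi_g,G)$ is $|G|(q^Nt(\alpha))^{2g-2}$.
\end{lm}

\begin{proof}
Let $L=\GL_n(q)$ and let $\chi$ be an irreducible character of $L$. By orthogonality, the central element $\sum_{x,y}[x,y]$ acts on $\chi$ by $(|L|/\chi(1))^2$. The element $\sum_{x,y}\Lambda(y)[x,y]$ acts by the same scalar if $\Lambda\chi=\chi$, and by zero otherwise. Each $\rho$ has $(q-1)^{2g}$ lifts to $\Phi$. Hence
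$$(q-1)^{2g}\sum_\rho w(\rho)=n|L|\sum_\chi\bigl(|L|/\chi(1)\bigr)^{2g-2},$$
where $\chi$ runs over the characters with $\Lambda\chi=\chi$ whose central character restricts to $\alpha$ on $\mu$.

In Green's classification \cite{Gr} each $\chi$ has a semisimple class $s$ attached to it, and multiplication by $\Lambda$ multiplies $s$ by a scalar of order $n$. So the characters fixed by $\Lambda$ correspond bijectively to the regular classes with characteristic polynomial $x^n-u$, $u\in\FF^\times$. The restriction of the central character to $\mu$ determines, and is determined by, the class of $u$ modulo $n$-th powers. Thus $(q-1)/n$ characters occur in the sum.

The class $s$ is split exactly when $u$ is an $n$-th power. Then $\chi$ is a twist of the character induced from $(1,\lambda,\dots,\lambda^{n-1})$, and $\alpha=\alpha_0$. Otherwise $\chi$ is cuspidal. In both cases $|L|/\chi(1)=q^N(q-1)t(\alpha)$.
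\end{proof}

A homomorphism to $G$ is \emph{reducible} if its image preserves a nonzero proper subspace of $\FF^n$.

\begin{lm}\label{reducible}
Every reducible $\rho\colon\pi_1(X)\to G$ has $\omega(\rho)=1$. The sum of their weights is
$$|G|\left(q^{N(2g-2)}+\frac{q-1}{n(q^n-1)}\right).$$
\end{lm}

\begin{proof}
The scalars are a direct factor of the stabilizer in $\GL_n(q)$ of a subspace of dimension $0<d<n$, since $\gcd(d,n-d)=1$. So a reducible $\rho$ has $\omega(\rho)=1$, and it has exactly $h=|\Hom(\pi_1(X),\FF^\times)|$ lifts $\pi_1(X)\to\GL_n(q)$.

Sums below run over isomorphism classes of finite continuous $\FF[\pi_1(X)]$-modules. Put $[V]=\lambda(\det(b_1|V))$, which is multiplicative in exact sequences. We must show that
\begin{equation}\label{goal}
\sum_{\substack{\dim V=n\\ V\text{ not simple}}}\frac{[V]}{|\Aut V|}
=\frac{hq^{N(2g-2)}}{q-1}+\frac{h}{n(q^n-1)}.
\end{equation}

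Let $f^V_{W,V'}$ be the number of submodules of $V$ isomorphic to $W$ with quotient isomorphic to $V'$. Counting extensions, and using the Euler characteristic formula and Poincar\'e duality on $X$, we get
\begin{equation}\label{hall}
|\Aut W||\Aut V'|\sum_V\frac{f^V_{W,V'}}{|\Aut V|}
=\frac{|\Ext^1(V',W)|}{|\Hom(V',W)|}
=q^{(2g-2)\dim W\dim V'}|\Hom(W,V')|.
\end{equation}

Let $m(W)$ be the value at $(0,W)$ of the M\"obius function of the lattice of submodules, and put $e(W)=m(W)/|\Aut W|$. Then $m(W)=0$ unless $W$ is semisimple, and $m$ is multiplicative over isotypic components. If $E$ is simple and its endomorphism field has $Q$ elements, then $m(E^r)=(-1)^rQ^{r(r-1)/2}$. For semisimple $K$ and $W'$ this gives
\begin{equation}\label{mult}
e(K\oplus W')\,f^{K\oplus W'}_{K,W'}=e(K)e(W').
\end{equation}
Since $n\ne p$, there is a character $\psi\colon\pi_1(X)\to\FF^\times$ with $\lambda(\psi(b_1))\ne1$. Tensoring by $\psi$ shows that
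\begin{equation}\label{vanish}
\sum_{\dim K=r}e(K)[K]^j=0\qquad(0<r<n,\ 0<j<n).
\end{equation}

For positive $j,d$ define
$$S_j(d)=\sum_{\dim W=d}\ \sum_{\dim V=n-jd}e(W)[W]^j\,\frac{[V]}{|\Aut V|}\,|\Hom(W,V)|,$$
which is zero if $jd>n$. For $\dim V=n$ we have $\sum_{W\subset V}m(W)=0$. Multiply by $[V]/|\Aut V|$, sum over $V$ and apply \eqref{hall}. This gives
\begin{equation}\label{rec}
\sum_{\dim V=n}\frac{[V]}{|\Aut V|}=-\sum_{d=1}^nq^{(2g-2)d(n-d)}S_1(d).
\end{equation}

Suppose $j,d<n$, and sort the maps $W\to V$ in $S_j(d)$ by their kernels $K$. By \eqref{mult} and \eqref{vanish}, the maps with $K\ne0$ contribute zero in total. Applying \eqref{hall} to the injective maps yields
$$S_j(d)=q^{(2g-2)d(n-(j+1)d)}S_{j+1}(d).$$
Therefore $S_1(d)=0$ for $1<d<n$, and
$$q^{(2g-2)(n-1)}S_1(1)=q^{N(2g-2)}S_n(1)=-\frac{hq^{N(2g-2)}}{q-1}.$$

It remains to find $S_1(n)$, the coefficient of $x^n$ in $\sum_We(W)[W]x^{\dim W}$. By \eqref{vanish} this equals the coefficient of $x^n$ in the logarithm of the series. The series is a product over the simple modules $E$, and Euler's identity reads
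$$\sum_{r\ge0}e(E^r)z^r=\sum_{r\ge0}\frac{z^r}{(1-Q)\cdots(1-Q^r)}
=\exp\Bigl(-\sum_{i\ge1}\frac{z^i}{i(Q^i-1)}\Bigr).$$
As $n$ is prime,
$$-S_1(n)=\sum_{\substack{\dim E=n\\E\text{ simple}}}\frac{[E]}{|\Aut E|}+\frac h{n(q^n-1)}.$$
Substituting in \eqref{rec} proves \eqref{goal}.
\end{proof}

\begin{lm}\label{small}
As $q\to\infty$, the number of irreducible homomorphisms $\pi_g\to G$ whose image does not contain $\PSL_n(q)$ is
$$O(q^{-1/2}\log q)\cdot|G|\bigl(q^Nt(\alpha)\bigr)^{2g-2},$$
uniformly in $n$, $g$ and $\alpha$.
\end{lm}

\begin{proof}
Put $D=q^{(n^2+n-2)/2}$. Since $q>n$, we have $q^Nt(\alpha)\ge D/3$. Let $M\subset G$ be a subgroup with $k(M)$ conjugacy classes. By Frobenius's formula, at most $|G|\,k(M)|M|^{2g-2}$ homomorphisms have image in a conjugate of $M$. So it suffices to bound
$$\sum_M k(M)\,(3|M|/D)^{2g-2}$$
over a set of subgroups whose conjugates contain all the images in question. The subgroups below satisfy $3|M|<D$ for large $q$, so we may take $g=2$.

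Each image lies in an irreducible maximal subgroup of $\PSL_n(q)$ or of $G$ which does not contain $\PSL_n(q)$. By Aschbacher's theorem \cite{As}, for prime $n$ such a subgroup satisfies one of the following.
\begin{enumerate}
\item It lies in a subfield subgroup $\PGL_n(q')$ with $q'\le\sqrt q$, in $\mathrm{PGU}_n(\sqrt q)$, or, for odd $nq$, in $\mathrm{SO}_n(q)$.
\item It normalizes a split torus or a Singer torus.
\item It is the normalizer of a group of extraspecial type, and has order at most $n^5$.
\item It is almost simple and belongs to none of the preceding classes.
\end{enumerate}

The groups $M$ named in (1) form $O(\log q)$ conjugacy classes. They satisfy $|M|\le q^{(n^2-1)/2}$, and $k(M)=O(q^{(n-1)/2})$ by \cite{FG}. They contribute $O(q^{-(n-1)/2}\log q)$.

For the other cases use $k(M)\le|M|$. If $n\ge11$, then $|M|<q^{3n}$ by \cite{Li}. The exceptions in that theorem, with socle $A_{n+1}$ or $A_{n+2}$, obey the same bound because $q>n$. By \cite{GLT} there are $O(n^6+n\log\log q)=O(q^6)$ classes of maximal subgroups. The contribution is $O(q^{6+9n}D^{-2})=O(q^{-25})$.

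If $n\le7$, the tables of \cite{BHR} show that (2), (3) and (4) give boundedly many classes, and that the groups in (3) and (4) have bounded order. Thus $|M|=O(q^{n-1})$, and the contribution is $O(q^{-(n-1)^2})$.
\end{proof}

\begin{pro}\label{reduction}
Assume Theorem \ref{exact}. There is an absolute constant $q_0$ with the following property. Let $q\ge q_0$ and $p\nmid t(\alpha)$, and let $a$ be a character of $\pi_1(X)$ of order $n$. Then at least $\frac12|G|(q^Nt(\alpha))^{2g-2}$ homomorphisms $\rho\colon\pi_1(X)\to G$ have image containing $\PSL_n(q)$ and satisfy $\Lambda\circ\rho\in\{1,a\}$. If $\alpha=1$, at least this many have image exactly $\PSL_n(q)$. In particular Theorem \ref{main} holds.
\end{pro}

\begin{proof}
Let $B_\alpha(a)$ be the part of the sum $N_\alpha(a)$ coming from homomorphisms whose image contains $\PSL_n(q)$. By \eqref{fourier}, the reducible homomorphisms contribute the quantity of Lemma \ref{reducible} to $N_\alpha(1)-N_\alpha(a)$. Since $\mathrm{sp}$ is surjective, Lemma \ref{small} bounds the contribution of the remaining ones whose image does not contain $\PSL_n(q)$. So
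$$B_\alpha(1)-B_\alpha(a)=|G|\bigl(q^Nt(\alpha)\bigr)^{2g-2}\bigl(1+O(q^{-1/2}\log q)\bigr).$$
Every term on the left has absolute value one, which gives the first assertion. If $\alpha=1$, then $B_\alpha(a)\ge0$, which gives the second.
\end{proof}

The hypothesis $p\nmid t(\alpha)$ enters the proof of Theorem \ref{exact} only through the next lemma.

\begin{lm}\label{algebra}
Assume $p\nmid t(\alpha)$. Let $P\ne1$ be a $p$-subgroup of $\SL_n(q)$, let $Z$ be the centre of the algebra $\FF[P]\subset M_n(\FF)$, and let $A$ be the prime-to-$p$ part of $Z^\times$. Let a group $\Gamma$ act on $Z$, each element acting as conjugation by a matrix. Suppose that a surjection $\beta\colon\Gamma\to\ZZ/n$ and a character $\theta$ of $A$ satisfy
$$\theta(\gamma z)=\theta(z)\Lambda(z)^{\beta(\gamma)}\qquad(\gamma\in\Gamma,\ z\in A).$$
Then $\ker\beta$ acts trivially on $Z$. Moreover, for each $\gamma\notin\ker\beta$ there are $y\in A$ and $\zeta\in\mu$ with $\gamma y=\zeta y$ and $\Lambda(y)\alpha(\zeta)\ne1$.
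\end{lm}

\begin{proof}
The algebra $Z$ is a product of fields, since $p\nmid q$. If $Z=\FF$, then $\bar\FF^n$ is isotypic for $P$. Its simple constituent has $p$-power dimension dividing $n$, so $P$ is scalar and hence trivial. Thus $Z\ne\FF$.

Let $\beta(\gamma)\ne0$. Then $\Lambda$ is trivial on $A^\gamma$, hence on $(Z^\gamma)^\times$. Write $Z^\gamma=\prod E_i$ as a product of fields, and let $\FF^n=\bigoplus V_i$ be the corresponding decomposition. The determinant on $E_i^\times$ is the $(\dim_{E_i}V_i)$-th power of the norm, and the norm is surjective. So $n$ divides each $\dim_{E_i}V_i$, which forces $Z^\gamma=\FF$.

It follows that $\gamma$ permutes the $\FF$-algebra maps $Z\to\bar\FF$ transitively. The corresponding eigenspaces in $\bar\FF^n$ therefore have equal dimension. So $\dim Z=n$, and $\gamma$ acts as an $n$-cycle. In particular $Z$ is its own centralizer in $M_n(\FF)$, and $P\subset Z^\times$.

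Since elements outside $\ker\beta$ act nontrivially, $\beta$ factors through the image of $\Gamma$ in $S_n$. The image of $\ker\beta$ is normal of index $n$ in this transitive group of prime degree, so it is trivial or transitive. It is trivial because $n^2\nmid n!$.

Let $\zeta$ generate $\mu$ and choose $0\neq y\in Z$ with $\gamma y=\zeta y$. Then $y$ is a unit, and replacing it by its prime-to-$p$ part we may assume $y\in A$. Its eigenvalues form a coset of $\mu$. So $y^n=u\in\FF^\times$, $Z\cong\FF[x]/(x^n-u)$ and $\det y=\zeta^Nu$. Since $\alpha_0^2=1$,
$$\Lambda(y)\alpha(\zeta)=\lambda(u)\cdot(\alpha/\alpha_0)(\zeta).$$
If $\lambda(u)=1$, then $Z\cong\FF^n$, so $p\mid q-1$ and therefore $\alpha\ne\alpha_0$. If $\lambda(u)\ne1$, then $Z$ is a field and $P$ consists of elements of norm one. So $p\mid(q^n-1)/(q-1)$, and therefore $\alpha=\alpha_0$. In both cases the product is not $1$.
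\end{proof}

\section{Covers with bad reduction}\label{covers}

Let $\cX$ be a smooth projective lift of $X$ over $W(k)$. Choose sections $\sigma_0,\sigma_1$ with distinct reductions $x_0,x_1$. Let $\Pi$ be the fundamental group of the geometric generic fibre of $\cX\setminus\sigma_1$. Identify $\Pi$ with $\hat\Phi$ so that $c$ generates an inertia group at $\sigma_1$. These choices define $\mathrm{sp}$.

\subsection{Patching}

Let $K$ be a finite extension of the fraction field of $W(k)$, with ring of integers $R$ and uniformizer $\varpi$. Let $F$ be the function field of $\cX_R$. Let $S\subset X(k)$ be a finite set containing $x_0,x_1$, and put $U=X\setminus S$. We use the following fields from \cite{HH}.
\begin{itemize}
\item $F_U$ is the fraction field of $\hat R_U$, the $\varpi$-adic completion of the ring of functions regular along $U$.
\item For $x\in S$, $F_x$ is the fraction field of $\hat R_x$, the complete local ring of $\cX_R$ at $x$.
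\item $F_x^\circ$ is the $\varpi$-adic completion of $F_x$. It contains $F_U$.
\end{itemize}
By \cite[Theorems 5.10 and 7.1]{HH}, for a finite group $H$ an $H$-Galois algebra over $F$ is equivalent to a system of $H$-Galois algebras over $F_U$ and the $F_x$, together with isomorphisms over the $F_x^\circ$.

Choose separable closures compatibly, and write $\Gamma,\Gamma_U,\Gamma_x,\Gamma_x^\circ$ for the absolute Galois groups of $F,F_U,F_x,F_x^\circ$. For pointed algebras the patching theorem says that restriction gives a bijection
\begin{equation}\label{patch}
\Hom(\Gamma,H)\cong\{(\rho_U,(\rho_x)_{x\in S}):\ \rho_U=\rho_x\text{ on }\Gamma_x^\circ\text{ for all }x\}.
\end{equation}
Let $J$ be the kernel of the surjection $\Gamma_U\to\pi_1(\Spec\hat R_U)=\pi_1(U)$.

Fix a central cyclic subgroup $C\subset H$ of order prime to $p$. Let $\cH$ be the finite set of homomorphisms $\rho\colon\Pi\to H$ with $\rho(c)\in C$. The section $\sigma_0$ splits the arithmetic fundamental group. For $K$ large, the resulting Galois action on $\cH$ is trivial, so each $\rho\in\cH$ extends uniquely to a homomorphism trivial on this section. We regard it as a homomorphism on $\Gamma$.

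The completion of $F$ at a closed point of $\cX_K$ contains $F_U$ or $F_x$, according to where the point specializes. So under \eqref{patch}, the set $\cH$ consists of the systems satisfying the following conditions.
\begin{enumerate}
\item[(a)] $\rho_U$ is unramified over $\Spec\hat R_U[1/\varpi]$.
\item[(b)] Each $\rho_x$ is unramified over $\Spec\hat R_x[1/\varpi]$ away from $\sigma_1$. Moreover $\rho_{x_1}$ maps inertia at $\sigma_1$ into $C$, and $\rho_{x_0}$ kills the decomposition groups at $\sigma_0$.
\end{enumerate}

\begin{lm}\label{inertia}
For suitable $K$ and $S$, the group $P(\rho)=\rho_U(J)$ is a $p$-group for every $\rho\in\cH$. If $C'\supset C$ is central of order prime to $p$, then $\rho\bmod C'$ is good if and only if $P(\rho)=1$.
\end{lm}

\begin{proof}
After adjoining a root of $\varpi$, Abhyankar's lemma shows that the inertia groups of every $\rho\in\cH$ at the $\varpi$-adic valuation of $F$ are $p$-groups. For each $\rho$, normalize $\cX_R$ in the corresponding Galois algebra. Enlarge $S$ so that, for all these finitely many normalizations, the irreducible components of the special fibre are disjoint over $U$.

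By Hensel's lemma the pull-back of such a normalization to $\hat R_U$ splits into pieces indexed by these components. Hence $\rho_U(\Gamma_U)$ lies in the stabilizer of a component, which is a decomposition group at $\varpi$. The fields $F$ and $F_U$ have the same $\varpi$-adic completion, so $\rho_U(\Gamma_U)$ equals the image of a decomposition group of $\Gamma_U$ at $\varpi$. Its inertia subgroup $P$ is therefore a normal $p$-subgroup.

Now $\rho_U\bmod P$ is unramified in codimension one on the regular scheme $\Spec\hat R_U$. By purity it kills $J$, so $\rho_U(J)=P$.

Finally, $P=1$ if and only if $\rho\bmod C'$ is unramified at $\varpi$. By purity this holds if and only if $\rho\bmod C'$ factors through $\pi_1(\cX_R)=\pi_1(X)$. Since \'etale covers of $\cX_R$ split along $\sigma_0$, this is equivalent to being good.
\end{proof}

\subsection{Twisting}

For each $p$-subgroup $P\ne1$ of $H$, choose an abelian normal subgroup $A(P)$ of $N_H(P)$ of order prime to $p$. It centralizes $P$.

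Let $\rho\in\cH$ have $P=P(\rho)\ne1$, and put $A=A(P)$. The group $\Gamma_U$ acts on $A$ by conjugation through $\rho_U$, and $J$ acts trivially. So $A$ is a $\pi_1(U)$-module. Call $P$ together with this action the \emph{type} of $\rho$.

Fix a type. Let $\cT$ be the finite abelian group of all triples $(\tau,(z_x),(\kappa_x))$ such that:
\begin{itemize}
\item $\tau\colon\pi_1(U)\to A$ is a continuous cocycle, and $z_x\in A$ for $x\in S$;
\item $\kappa_x\colon\Gamma_x\to C$ is trivial for $x\ne x_1$, and $\kappa_{x_1}$ is a character of the extension $F_{x_1}(s^{1/|C|})/F_{x_1}$, where $s$ is a local equation of $\sigma_1$;
\item $\tau(\delta)=\kappa_x(\delta)\,z_x\,(\delta z_x)^{-1}$ for all $x\in S$ and $\delta\in\Gamma_x^\circ$.
\end{itemize}
Let $\cT_0$ be the subgroup on which all $\kappa_x$ are trivial. An element of $\cT_0$ is a pointed $A$-torsor on $U$, trivialized over the punctured formal neighbourhood of each point of $S$. So there is an exact sequence
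\begin{equation}\label{hc}
1\to A\to\cT_0\to H^1_c(U,A)\to1.
\end{equation}

\begin{pro}\label{action}
The group $\cT$ acts on the elements of $\cH$ of the given type by
$$\rho_U\mapsto\tau\rho_U,\qquad\rho_x\mapsto\kappa_x\cdot z_x\rho_xz_x^{-1}.$$
\end{pro}

\begin{proof}
The cocycle condition makes $\tau\rho_U$ a homomorphism. The last condition on the triple says that the new homomorphisms agree on each $\Gamma_x^\circ$, so \eqref{patch} applies. Condition (a) is preserved because $\tau$ factors through $\pi_1(\Spec\hat R_U)$. Condition (b) is preserved by conjugation and by multiplication by $\kappa_x$.

The type is unchanged, since $\tau$ is trivial on $J$ and $A$ is abelian. Commutativity of $A$ also shows that the formulas define an action.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cong}]
Take $C=1$, so that $\cH=\Hom(\pi_g,H)$. Let $A(P)$ be the prime-to-$p$ part of the centre of $C_H(P)$. If $u$ is a central element of $P$ of order $p$, then the centre of $C_H(u)$ lies in the centre of $C_H(P)$. So $m$ divides $|A(P)|$.

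Fix a type. The Grothendieck--Ogg--Shafarevich formula \cite[V, 2.12]{Mi}, applied to the composition factors of $A$, shows that $|A|^{2g-2+|S|}$ divides $|H^1_c(U,A)|$. The subgroup of $\cT_0$ on which all $z_x=1$ has index dividing $|A|^{|S|}$. By \eqref{hc}, its order is divisible by $|A|^{2g-1}$. It acts freely, as $\tau\rho_U=\rho_U$ implies $\tau=1$. So the number of bad homomorphisms of each type is divisible by $m^{2g-1}$.
\end{proof}

\subsection{Linear groups}

Let $H\subset\GL_n(q)$ be the group of matrices whose determinant has order prime to $p$, and take $C=\mu$. Since $p\ne n$, the group $H$ maps onto $G$, with central kernel $C'$ of order prime to $p$. Each homomorphism $\pi_g\to G$ has $|C'|^{2g}$ lifts in $\cH$. By Lemma \ref{inertia}, it is bad exactly when its lifts $\rho$ have $P(\rho)\ne1$. Its weight is
$$w(\rho)=\Lambda(\rho(b_1))\,\alpha(\rho(c)).$$
Every $p$-subgroup $P$ of $H$ lies in $\SL_n(q)$. Take for $A(P)$ the group $A$ of Lemma \ref{algebra}.

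\begin{pro}\label{cancel}
If $p\nmid t(\alpha)$, the weights of the elements of $\cH$ of any given type sum to zero.
\end{pro}

\begin{proof}
Let $(\tau,(z_x),(\kappa_x))\in\cT$. Then $\det\tau$ is a character of $\pi_1(U)$ which is trivial on each $\Gamma_x^\circ$. So it is a character $d$ of $\pi_1(X)$. By \eqref{patch}, twisting multiplies $\det\rho$ by $d$. It also multiplies the scalar $\rho(c)$ by the value $\kappa_{x_1}(c)$ of $\kappa_{x_1}$ on the corresponding inertia generator. Thus it multiplies $w(\rho)$ by
$$\nu=\lambda(d(b_1))\,\alpha(\kappa_{x_1}(c)).$$
This is a character of $\cT$. It suffices to show that $\nu\ne1$.

Suppose $\nu$ is trivial on $\cT_0$. Evaluation at $b_1$ on $H^1(X,\ZZ/n)$ is the cup product with a class $\beta\colon\pi_1(X)\to\ZZ/n$. Specialization preserves cup products, so $\beta(a_1)\ne0$ and $\beta$ kills the other generators.

Consider the map $\ZZ/n\to\Hom(A,\CC^\times)$ sending $1$ to $\Lambda|_A$. By \eqref{hc} and our assumption, the image of $\beta$ in $H^1(U,\Hom(A,\CC^\times))$ is orthogonal to $H^1_c(U,A)$. By Poincar\'e duality it is zero. This means that there is a character $\theta$ of $A$ with
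$$\theta(\gamma z)=\theta(z)\Lambda(z)^{\beta(\gamma)}\qquad(\gamma\in\pi_1(U),\ z\in A).$$
By Lemma \ref{algebra}, $\pi_1(U)$ acts on $A$ through $\beta$. Moreover there are $y\in A$ and $\zeta\in\mu$ with $a_1y=\zeta y$ and $\Lambda(y)\alpha(\zeta)\ne1$.

Let the free group $\Phi$ act on $A$ through $\beta$. Let $\tau$ be the cocycle on $\Phi$ with $\tau(b_1)=y$ which is trivial on all other generators. Then
$$\tau(c)=(a_1y)\,y^{-1}=\zeta.$$
The homomorphism $(\tau,\beta)\colon\Pi\to A\rtimes\ZZ/n$ has image of order prime to $p$. By the specialization theorem \cite[XIII]{SGA1}, it comes from a cover of $\cX_R$ which is \'etale away from $\sigma_1$ and tame along $\sigma_1$. In this way $\tau$ becomes a cocycle on $\Gamma$.

On $\Gamma_U$ this cocycle factors through $\pi_1(U)$. On $\Gamma_x$ it is trivial for $x\ne x_1$, since $\hat R_x$ is strictly henselian. By Abhyankar's lemma, on $\Gamma_{x_1}$ it is a Kummer character $\kappa_{x_1}$ with values in $\mu$ and $\kappa_{x_1}(c)=\zeta$. So $\tau$ defines an element of $\cT$ with all $z_x=1$. The value of $\nu$ on this element is $\Lambda(y)\alpha(\zeta)\ne1$.
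\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
By Proposition \ref{cancel}, the weights of the bad homomorphisms $\pi_g\to G$ sum to zero. Lemma \ref{top} therefore gives
$$\sum_a a(b_1)N_\alpha(a)=|G|\bigl(q^Nt(\alpha)\bigr)^{2g-2}.$$
The class of $b_1$ can be any nonzero element of $H_1$, so \eqref{fourier} applies.
\end{proof}

By Proposition \ref{reduction}, this also completes the proofs of Theorem \ref{main} and Corollary \ref{comm}. Theorem \ref{exact} has no lower bound on $q$, so small groups can be treated directly.

\begin{example}
\emph{Every smooth projective curve of genus at least two in characteristic $3$ has a connected \'etale $A_5$-cover.}

Take $n=2$, $q=5$ and $\alpha=1$. Then $G=S_5$ and $t(\alpha)=4$, so $N_1(1)-N_1(a)=120\cdot20^{2g-2}$. By Lemma \ref{reducible}, the reducible homomorphisms account for $120\cdot5^{2g-2}+10$ of this difference. An irreducible proper subgroup of $A_5=\PSL_2(5)$ lies in a conjugate of $A_4$ or of $S_3$. By Frobenius's formula, the number of surjections $\pi_1(X)\to A_5$ is at least
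$$120\cdot20^{2g-2}-120\cdot5^{2g-2}-10-60\Bigl(\tfrac{28}9\,12^{2g-2}+\tfrac94\,6^{2g-2}\Bigr).$$
This equals $13250$ for $g=2$ and is positive for all $g\ge2$. In contrast, a curve of $3$-rank zero has no connected \'etale cover with group $\ZZ/3$, the Sylow $3$-subgroup of $A_5$.
\end{example}

\begin{rmk}\label{limit}
Twisting requires a nontrivial normal subgroup of $N_H(P)$ of order prime to $p$. It gives nothing when $C_H(P)$ is a $p$-group, as happens for a Sylow $p$-subgroup of $\PSL_2(p)$. A proof that $\pi_1^c(X)$ is free for every projective curve would have to produce covers with such groups as well.
\end{rmk}

\begin{thebibliography}{HOPS}
\bibitem[As]{As} M. Aschbacher, \emph{On the maximal subgroups of the finite classical groups}, Invent. Math. 76 (1984).
\bibitem[Bo]{Bo} N. Borne, \emph{A relative Shafarevich theorem}, Math. Z. 248 (2004).
\bibitem[BW]{BW} I. Bouw and S. Wewers, \emph{Stable reduction of modular curves}, in Modular Curves and Abelian Varieties, Progr. Math. 224, 2004.
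\bibitem[BHR]{BHR} J. Bray, D. Holt and C. Roney-Dougal, \emph{The Maximal Subgroups of the Low-Dimensional Finite Classical Groups}, Cambridge Univ. Press, 2013.
\bibitem[FG]{FG} J. Fulman and R. Guralnick, \emph{Bounds on the number and sizes of conjugacy classes in finite Chevalley groups with applications to derangements}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem[Gr]{Gr} J. A. Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).
\bibitem[GLT]{GLT} R. Guralnick, M. Larsen and P. H. Tiep, \emph{Representation growth in positive characteristic and conjugacy classes of maximal subgroups}, Duke Math. J. 161 (2012).
\bibitem[Ha]{Ha} D. Harbater, \emph{Abhyankar's conjecture on Galois groups over curves}, Invent. Math. 117 (1994).
\bibitem[HH]{HH} D. Harbater and J. Hartmann, \emph{Patching over fields}, Israel J. Math. 176 (2010).
\bibitem[HOPS]{HOPS} D. Harbater, A. Obus, R. Pries and K. Stevenson, \emph{Abhyankar's conjectures in Galois theory: current status and future directions}, Bull. Amer. Math. Soc. 55 (2018).
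\bibitem[HRV]{HRV} T. Hausel and F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).
\bibitem[HT]{HT} T. Hausel and M. Thaddeus, \emph{Mirror symmetry, Langlands duality, and the Hitchin system}, Invent. Math. 153 (2003).
\bibitem[Ku]{Ku} M. Kumar, \emph{The fundamental group of affine curves in positive characteristic}, J. Algebra 399 (2014).
\bibitem[Li]{Li} M. Liebeck, \emph{On the orders of maximal subgroups of the finite classical groups}, Proc. London Math. Soc. 50 (1985).
\bibitem[Mi]{Mi} J. S. Milne, \emph{\'Etale Cohomology}, Princeton Univ. Press, 1980.
\bibitem[Ob]{Ob} A. Obus, \emph{Good reduction of three-point Galois covers}, Algebr. Geom. 4 (2017).
\bibitem[PS]{PS} A. Pacheco and K. Stevenson, \emph{Finite quotients of the algebraic fundamental group of projective curves in positive characteristic}, Pacific J. Math. 192 (2000).
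\bibitem[Ra1]{Ra1} M. Raynaud, \emph{Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar}, Invent. Math. 116 (1994).
\bibitem[Ra2]{Ra2} M. Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).
\bibitem[Re]{Re} M. Reineke, \emph{Counting rational points of quiver moduli}, Int. Math. Res. Not. (2006).
\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, 1971.
\bibitem[St]{St} K. Stevenson, \emph{Galois groups of unramified covers of projective curves in characteristic $p$}, J. Algebra 182 (1996).
\bibitem[Ta]{Ta} A. Tamagawa, \emph{Finiteness of isomorphism classes of curves in positive characteristic with prescribed fundamental groups}, J. Algebraic Geom. 13 (2004).
\end{thebibliography}

\end{document}
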